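\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{titlesec}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\titleformat{\section}[hang]{\scshape\large\bfseries\filcenter}{\S\thesection}{4pt}{}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\len}{length}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}

\allowdisplaybreaks

\begin{document}

\begin{center}
\Large{\bfseries Zeros of Systems of Quadratic Forms\\ in Nearly Linearly Many Variables}
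\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $K$ be a finite extension of $\QQ_p$. We prove that any $r$ quadratic forms over $K$ in more than $Cr\log(2r)$ variables have a common non-trivial zero, where $C$ is an absolute constant. We prove a bound of the same order for every totally imaginary number field. Earlier bounds for these fields were quadratic in $r$, and the new ones are best possible up to the logarithm. The main tool is a count of the low-rank elements in a space of bilinear forms over a finite field, which we obtain from the structure of spaces of forms of bounded rank.
\end{abstract}

\section{Introduction}

All vector spaces in this paper are finite-dimensional, a \textit{$p$-adic field} is a finite extension of $\QQ_p$, and $\log$ without a subscript is to base 2. For a field $K$, let $u_r(K)$ be the largest $n$ for which there are $r$ quadratic forms on $K^n$ whose only common zero is 0.\\

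If $K$ is a $p$-adic field or a totally imaginary number field, then $u_1(K) = 4$ by the work of Hasse. Taking $r$ forms in disjoint sets of variables shows that $u_r(K) \geq 4r$. For $p$-adic fields, the quadratic case of Artin's conjecture predicts that equality holds; see the survey~\cite{HBsurvey}. The basic upper bound is due to Leep~\cite{Leep}.

\begin{theorem}[Leep]\label{leep}
If $K$ is a $p$-adic field or a totally imaginary number field, then $u_r(K) \leq 2r^2 + 2r$.
\end{theorem}

For $p$-adic fields, the conjectured value is known for $r = 2$, by Demyanov~\cite{Demyanov} and by Birch, Lewis and Murphy~\cite{BLM}. Ax and Kochen~\cite{AxKochen} proved that $u_r(\QQ_p) = 4r$ when $p$ is sufficiently large in terms of $r$, and Heath-Brown~\cite{HB} proved that $u_r(K) = 4r$ whenever the residue field of $K$ has at least $(2r)^r$ elements. For a fixed field these results cover only finitely many $r$. Theorem~\ref{leep} has been sharpened for $p$-adic fields, for instance by Martin~\cite{Martin} to $2r^2$ for even $r$ and $2r^2+2$ for odd $r$. To our knowledge, however, no bound of the form $o(r^2)$ was known for any $p$-adic field or any number field.\\

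The order of growth of $u_r(K)$ has therefore been an open problem, with the known bounds $r$ and $r^2$. We determine it up to a logarithmic factor.

\begin{theorem}[Local fields]\label{local}
There is an absolute constant $C$ such that $u_r(K) \leq Cr\log(2r)$ for every $p$-adic field $K$ and every $r \geq 1$.
\end{theorem}

\begin{theorem}[Number fields]\label{global}
There is an absolute constant $C$ such that $u_r(K) \leq Cr\log(2Dr)$ for every totally imaginary number field $K$ of degree $D$ and every $r \geq 1$.
\end{theorem}

Thus $u_r(K) = r^{1+o(1)}$ for all these fields, including the dyadic ones. We do not prove the exact value $4r$, or a linear bound. The proof gives $C = 70000$ in Theorem~\ref{local}, and we have not tried to optimize this.

There is also a consequence over $\QQ$. Rydin Myerson~\cite{Myerson} proved the Hasse principle for smooth complete intersections of $r$ quadrics in $n \geq 9r$ variables. By Theorem~\ref{local}, when $n > 70000\, r\log(2r)$ such a variety has a rational point as soon as it has a real point.\\

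Both theorems rest on a statement about finite fields, for which we need a definition. Let $\cB$ be a vector space of symmetric bilinear forms on a vector space $V$. For a subspace $U \leq V$, write $\cB(U)$ for the space of forms in $\cB$ that vanish on $U \times U$. Given $m > 0$, we say that $\cB$ is \textit{$m$-stable} if
\[\codim U \geq m \dim \cB(U) \qquad \text{for all } U \leq V.\]

\begin{theorem}[Counting forms of low rank]\label{counting}
Let $\cB$ be an $m$-stable space of dimension at most $r$ over a finite field $\FF_q$, and let $0 < a \leq r$. Then $\cB$ has at most $q^{1400\, a \log(2r/a)}$ elements of rank at most $am$.
\end{theorem}

For fixed $q$ and $a \geq 2$ the exponent is of the right order, as one sees from the span of $r$ forms of rank $2m$ in disjoint sets of variables.\\

One step of the proof has a parallel in a paper of Mili\'cevi\'c~\cite{Milicevic}, who showed that a multilinear variety of density $c$ over $\FF_p$ contains one defined by $O(\log_p c^{-1} + 1)$ multilinear forms. His idea is to approximate the variety from outside by a few combinations of its equations, and then to restrict to a variety of lower order, of codimension linear in $\log c^{-1}$, on which the approximation is exact.

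We take a similar step for a space $\cY$ of bilinear forms of rank at most $T$, whose common zero set has density at least $q^{-T}$. We choose a few forms in $\cY$, and a subspace $U$ of codimension $O(T)$ such that not only the chosen forms but all of $\cY$ vanish on $U \times U$. The additional point is that $U$ can be made to depend on the chosen forms alone. Hence there are few possibilities for $U$, and Theorem~\ref{counting} follows by counting. Since we need this property, we argue directly and do not quote the theorem of~\cite{Milicevic}. Nor do we use the equivalence of partition rank and analytic rank, recently proved by Chen and Ye~\cite{ChenYe}.\\

Several ideas are borrowed. Deducing $p$-adic solubility from a non-singular zero of a minimized system goes back to~\cite{BLM, BirchLewis}. The closest earlier work is that of Heath-Brown~\cite{HB}, who also finds such a zero by counting forms of low rank. He counts them using the dimension and degree of determinantal varieties, which is why he needs a large residue field. Theorem~\ref{counting} is an analogue for matrix rank of the cut counting bound of Karger and Stein~\cite{KargerStein}, of its extension to codes by Khanna, Putterman and Sudan~\cite{KPS}, and of the reverse Minkowski theorem of Regev and Stephens-Davidowitz~\cite{RSD}. Counting by means of a small family of containers originates with Kleitman and Winston~\cite{KW}. Finally, the proof of Theorem~\ref{global} uses the repulsion principle for exponential sums from~\cite{Myerson}, which builds on work of Bentkus and G\"otze and of M\"uller.

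\section{Preliminaries}

We write $B|_U$ for the restriction of a symmetric bilinear form $B$ to $U \times U$, and $\cB|_U$ for the space of all such restrictions, which is isomorphic to $\cB/\cB(U)$. The \textit{radical} of $B$ is $\rad B = \{x : B(x, \cdot) = 0\}$, and $\rank B$ is its codimension. A subspace of an $m$-stable space is $m$-stable. Taking $U = \rad B$ shows that every non-zero element $B$ of an $m$-stable space has rank at least $m$.

The \textit{polar form} of a quadratic form $Q$ is $Q(x+y) - Q(x) - Q(y)$. In characteristic 0, we call a space of quadratic forms $m$-stable if the space of its polar forms is. Given quadratic forms $Q_1, \dots, Q_r$ with polar forms $B_1, \dots, B_r$, a point $x$ is \textit{non-singular} if the linear forms $B_1(x, \cdot), \dots, B_r(x, \cdot)$ are independent. A non-singular zero of a space of quadratic forms is a non-singular common zero of a basis.\\

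We begin by observing that stability can always be arranged by passing to a subspace.

\begin{lemma}[Stabilization]\label{stabilize}
Let $\cB$ be a space of symmetric bilinear forms on $V$, let $m > 0$, and put $\sigma(U) = \codim U - m\dim\cB(U)$. Every $U \leq V$ has a subspace $U^*$ such that $\sigma(U^*) \leq \sigma(U)$ and $\cB|_{U^*}$ is $m$-stable. In particular, $\cB$ has an $m$-stable restriction to a subspace of codimension at most $m \dim \cB$.
\end{lemma}

\begin{proof}
Let $U^*$ minimize $\sigma$ among the subspaces of $U$. For $W \leq U^*$, the inequality $\sigma(W) \geq \sigma(U^*)$ reads $\dim(U^*/W) \geq m \dim\big(\cB(W)/\cB(U^*)\big)$, which is the required stability. For the last statement take $U = V$ and note that $\sigma(V) = 0$.
\end{proof}

The following lemma is a variant of the theorems of Flanders~\cite{Flanders} and Meshulam~\cite{Meshulam} on spaces of matrices of bounded rank. For a related use of Schur complements over small fields, see~\cite{MoshZhu}.

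\begin{lemma}[Ranks along a chain of radicals]\label{chain}
Let $\cY$ be a space of symmetric bilinear forms on $U_0$. Suppose that $Z_1, \dots, Z_L \in \cY$ and $U_0 \geq U_1 \geq \dots \geq U_L$ satisfy $U_i \leq \rad(Z_i|_{U_{i-1}})$ for each $i$. Put $t_i = \rank(Z_i|_{U_{i-1}})$. Then some element of $\cY$ has rank at least $\frac12(t_1 + \dots + t_L)$.
\end{lemma}

\begin{proof}
We use induction on $L$, the case $L = 0$ being trivial. Choose $Y \in \cY$ with $\rho = \rank(Y|_{U_1}) \geq \frac12(t_2 + \dots + t_L)$. Let $E$ be a complement of $\rad Z_1$ in $U_0$, and let $E'$ be a complement of $\rad(Y|_{U_1})$ in $U_1$. On $E \oplus E'$, the forms $Y$ and $Z_1$ have matrices
\[\begin{pmatrix} M & N \\ N^T & M' \end{pmatrix} \qquad \text{and} \qquad \begin{pmatrix} Z & 0 \\ 0 & 0 \end{pmatrix},\]
where $M'$ and $Z$ are invertible of sizes $\rho$ and $t_1$. Put $S = M - N{M'}^{-1}N^T$. The ranks of $Y$ and $Y + Z_1$ on $E \oplus E'$ are $\rho + \rank S$ and $\rho + \rank(S + Z)$. Since $\rank S + \rank(S+Z) \geq t_1$, one of them is at least $\rho + t_1/2$.
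\end{proof}

We also need a numerical form of stability. A \textit{weighting} of $\cB$ consists of a basis $B_1, \dots, B_r$ of $\cB$, a basis $e_1, \dots, e_n$ of $V$, and non-negative reals $a_1, \dots, a_r$, $b_1, \dots, b_n$ such that $B_k(e_i, e_j) = 0$ whenever $b_i + b_j < a_k$.

\begin{lemma}[Weightings]\label{weights}
If $\cB$ is $m$-stable, then every weighting satisfies $\sum_i b_i \geq \frac{m}{2} \sum_k a_k$.
\end{lemma}

\begin{proof}
For $u > 0$, the forms $B_k$ with $a_k > 2u$ vanish on the span of the $e_i$ with $b_i \leq u$. Hence $|\{i : b_i > u\}| \geq m|\{k : a_k > 2u\}|$. Integrate over $u \in (0, \infty)$.
\end{proof}

The remaining two lemmas are needed only for Theorem~\ref{global}. The first uses the following theorem of Kempf~\cite[Corollary 4.3]{Kempf}, in the way it is used by Derksen~\cite{Derksen}. Let a connected reductive group act on an affine variety $X$, all over a perfect field $K$. Let $X_0$ be a closed invariant subvariety defined over $K$, and suppose that the closure of the geometric orbit of $x \in X(K)$ meets $X_0$. Then some one-parameter subgroup defined over $K$ moves $x$ to a limit in $X_0$.

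\begin{lemma}[Field extensions]\label{extension}
Let $K$ have characteristic 0 and let $m$ be a positive integer. If $\cB$ is $2m$-stable over $K$, then $\cB \otimes K'$ is $m$-stable for every extension $K'$ of $K$.
\end{lemma}

\begin{proof}
Suppose that over $K'$ a $k$-dimensional space of these forms vanishes on a subspace of codimension $w < mk$. Such pairs of subspaces form a closed $K$-subvariety of a product of Grassmannians, so there is such a pair over $\overline{K}$. Extending bases of the two subspaces gives a weighting over $\overline{K}$ with weights in $\{0,1\}$, $\sum_i b_i = w$ and $\sum_l a_l = k$.

Let $X$ be the space of quadruples $(M, G, H, z)$, where $M$ is a column of $r = \dim\cB$ symmetric $n \times n$ matrices, $G$ and $H$ are square matrices of sizes $n$ and $r$, and $z$ is a scalar. The group $\mathrm{GL}_n \times \mathrm{GL}_r$ acts on the right by
\[(M, G, H, z)\cdot(g,h) = \big(h^{-1}(g^T M g),\; Gg,\; Hh,\; z (\det h)^m (\det g)^{-1}\big),\]
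where $g^TMg$ is formed entry by entry. Let $X_0 = \{z = 0\}$, and let $x = (M, I, I, 1)$, where $M$ lists a basis of $\cB$.

Consider a one-parameter subgroup $(g(\tau), h(\tau))$ with eigenvalues $\tau^{b_i}$ and $\tau^{a_l}$. In the corresponding bases, it multiplies $B_l(e_i,e_j)$ by $\tau^{b_i + b_j - a_l}$. So it moves $x$ to a limit in $X_0$ as $\tau \to 0$ exactly when these data are a weighting with $\sum_i b_i < m\sum_l a_l$. We have such a subgroup over $\overline{K}$, so by Kempf's theorem there is one over $K$. It is diagonalizable over $K$, and this contradicts Lemma~\ref{weights}.
\end{proof}

The last lemma is the tangent space argument used in~\cite{HB}.

\begin{lemma}[Dimension of the low-rank locus]\label{dimension}
If $\cB$ is $m$-stable over $\CC$ and $t \geq 0$, then the variety $\{B \in \cB : \rank B \leq t\}$ has dimension at most $t/m$.
\end{lemma}

\begin{proof}
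Consider the locus where the rank is exactly $t' \leq t$, and a point $B$ on it. Choose a basis in which $B$ is an invertible $t' \times t'$ block bordered by zeros. Differentiating the minors of size $t'+1$ that contain this block shows that the tangent space at $B$ lies in $\cB(\rad B)$. This space has dimension at most $t'/m$.
\end{proof}

\section{Proof of Theorem~\ref{counting}}

Fix $q$ and $r$. For reals $s, a > 0$, let $g(s,a)$ be the supremum of
\[\log_q |\{B \in \cB : \rank B \leq am\}|\]
over all $m > 0$ and all $m$-stable spaces $\cB$ over $\FF_q$ of dimension at most $s$. Then $g(s,a) \leq s$, and $g(s,a) = 0$ if $a < 1$. Hence there is a least real number $A \geq 2$ such that
\begin{equation}\label{defA}
g(s,a) \leq A\, a \log(2s/a) \qquad \text{whenever } 0 < a \leq s \leq r.
\end{equation}
We shall show that~\eqref{defA} implies the same inequality with $128 \log A$ in place of $A$. The main step is to place every space of low-rank forms in one of a small number of containers.

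\begin{lemma}[Containers]\label{containers}
Let $\cB$ be an $m$-stable space of forms on $V$, of dimension at most $s$, where $0 < s \leq r$. There is a family of at most $q^{8s\log A}$ subspaces of $\cB$, each of dimension at most $s/2$, with the following property. Every subspace $\cY \leq \cB$ whose elements all have rank at most $T = ms/8$ is contained in a member of the family.
\end{lemma}

\begin{proof}
Put $\sigma(U) = \codim U - \frac{m}{2}\dim\cB(U)$. For every $U \leq V$ fix, independently of $\cY$, a subspace $U^*$ given by Lemma~\ref{stabilize} with parameter $m/2$.

Given $\cY$, set $U_0 = V$ and proceed as follows. Having defined $U_{i-1}$, choose $Z_i \in \cY$ for which $t_i = \rank(Z_i|_{U_{i-1}})$ is largest. If $t_i = 0$, stop. Otherwise put
\[U_i = \big(\rad(Z_i|_{U_{i-1}})\big)^*.\]
The dimensions strictly decrease, so the process ends with some $U_L$, and then $\cY \leq \cB(U_L)$. Our family consists of all the spaces $\cB(U_L)$ that arise in this way.

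We first bound their dimension. Passing from $U_{i-1}$ to $\rad(Z_i|_{U_{i-1}})$ increases $\sigma$ by at most $t_i$, and passing on to $U_i$ does not increase it. By the $m$-stability of $\cB$ and Lemma~\ref{chain},
\[\frac{m}{2}\dim\cB(U_L) \leq \sigma(U_L) \leq t_1 + \dots + t_L \leq 2T.\]
Thus $\dim \cB(U_L) \leq s/2$.

To count the spaces, put $R_i = t_i + \dots + t_L$. Lemma~\ref{chain} applied to $\cY|_{U_{i-1}}$, together with the maximality of $t_i$, gives $t_i \geq R_i/2$. Therefore $R_{i+1} \leq R_i/2$, and
\[t_i \leq R_i \leq 2^{2-i}T = 2^{-i}s \cdot \frac{m}{2}.\]
The subspace $U_L$ is determined by the sequence of restrictions $Z_i|_{U_{i-1}}$, which we continue by zeros after the process stops. Once its first $i-1$ terms are known, so is $U_{i-1}$, and the $i$th term is an element of rank at most $2^{-i}s \cdot \frac m2$ of the $\frac{m}{2}$-stable space $\cB|_{U_{i-1}}$. There are at most $q^{g(s, 2^{-i}s)}$ such elements. By~\eqref{defA} and the trivial bound,
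\[\sum_{i \geq 1} g(s, 2^{-i}s) \leq s\sum_{i \geq 1}\min\big(1, A(i+1)2^{-i}\big) \leq s\sum_{i \geq 1}\min\big(1, 2A \cdot 2^{-i/2}\big).\]
Splitting the last sum at $i = \lceil 2\log(2A) \rceil$ shows that it is at most $2\log A + 6 \leq 8 \log A$, as required.
\end{proof}

A single container holds a whole tuple of low-rank forms, so the cost of specifying it is shared among the members of the tuple. This gives the theorem.

\begin{proof}[Proof of Theorem~\ref{counting}]
Let $0 < a \leq s \leq r$, and suppose first that $s \geq 8a$. Put $j = \lfloor s/(8a) \rfloor$, so that $j \geq s/(16a)$. Let $\cB$ be $m$-stable of dimension at most $s$, and let $X$ be the set of its elements of rank at most $am$. Any $j$ elements of $X$ span a space in which all ranks are at most $jam \leq ms/8$. They therefore lie in a common container from Lemma~\ref{containers}. Each container is $m$-stable of dimension at most $s/2$, so
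\[|X|^j \leq q^{8s\log A}\, q^{j\, g(s/2,\, a)}.\]
It follows that
\[g(s,a) \leq 128\, a \log A + g(s/2, a).\]

Now start from any $s \in [a, r]$ and apply this inequality until the first argument is less than $8a$. This takes at most $\log(s/a)$ steps, and the final value of $g$ is at most $8a$. Hence
\[g(s,a) \leq 128\, a \log A \cdot \log(s/a) + 8a \leq (128\log A)\, a\log(2s/a).\]
By the minimality of $A$ we have $A \leq 128 \log A$, which forces $A < 1400$.
\end{proof}

\section{Proof of Theorem~\ref{local}}

Put $m_0(r) = \lceil 22400\log(2r) \rceil$. We first show that a stable system over a finite field takes every value at a non-singular point. Characteristic 2 is allowed.

\begin{lemma}[Non-singular solutions over finite fields]\label{finite}
Let $Q = (Q_1, \dots, Q_r)$ be quadratic forms on $\FF_q^n$ whose polar forms are a basis of an $m_0(r)$-stable space. Then for every $c \in \FF_q^r$ there is a non-singular point $x$ with $Q(x) = c$.
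\end{lemma}

\begin{proof}
For $\lambda \in \FF_q^r$ let $B_\lambda$ be the polar form of $\lambda \cdot Q$, and write $m_0 = m_0(r)$. For every $t > 0$ we have
\begin{equation}\label{few}
|\{\lambda : \rank B_\lambda \leq t\}| \leq q^{t/16}.
\end{equation}
This follows from Theorem~\ref{counting} with $a = t/m_0$ when $t \leq m_0r$, and it is trivial otherwise. Since non-zero forms have rank at least $m_0$,
\begin{equation}\label{small}
\sum_{\lambda \neq 0} q^{-\frac14\rank B_\lambda} \leq \sum_{t \geq m_0} q^{-3t/16} < \frac{1}{10}.
\end{equation}

Let $\psi$ be a non-trivial additive character of $\FF_q$. For any subspace $U$, squaring and substituting $x' = x + y$ gives
\[\big|\mathbb{E}_{x \in U}\, \psi(\mu \cdot Q(x))\big|^2 \leq \mathbb{E}_{y \in U}\big|\mathbb{E}_{x \in U}\,\psi(B_\mu(x,y))\big| = q^{-\rank(B_\mu|_U)}.\]
By orthogonality of characters and~\eqref{small}, the solutions of $Q(x) = c$ have density at least $\frac{9}{10}q^{-r}$ in $\FF_q^n$.

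Every singular point lies in $\rad B_\lambda$ for some $\lambda \neq 0$. Fix such a $\lambda$, and put $U = \rad B_\lambda$ and $t = \rank B_\lambda$. We have $\rank(B_\mu|_U) \geq \rank B_\mu - 2t$, and this is at least $\frac12\rank B_\mu$ when $\rank B_\mu > 4t$. By~\eqref{few} and~\eqref{small}, the solutions lying in $U$ have density in $\FF_q^n$ at most
\[q^{-t-r}\sum_{\mu} q^{-\frac12\rank(B_\mu|_U)} \leq q^{-t-r}\Big(q^{t/4} + \frac{1}{10}\Big) \leq 2q^{-r}q^{-3t/4}.\]
Summing over $\lambda \neq 0$ and using~\eqref{small} again, the singular solutions have density at most $\frac15 q^{-r}$. Hence some solution is non-singular.
\end{proof}

Removing the logarithm from this lemma would have a consequence even for diagonal forms. If $v_1, \dots, v_n$ is a union of $M$ bases of $\FF_3^r$, then the coordinates of $\sum_i x_i^2v_i$ span an $(M/3)$-stable space, and the values of this map are the subset sums of the $v_i$. So Lemma~\ref{finite} contains, up to the constant, the case $p = 3$ of the logarithmic bound of Alon, Linial and Meshulam~\cite{ALM}. With a constant in place of $m_0(r)$ it would give the case $p=3$ of the additive basis conjecture of~\cite{JLPT}.\\

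Next we pass to $p$-adic fields, by choosing an integral model whose reduction is stable.

\begin{lemma}[Non-singular zeros over $p$-adic fields]\label{padic}
Let $K$ be a $p$-adic field and let $r \geq 1$. Every $3m_0(r)$-stable space $\cQ$ of quadratic forms on $K^n$, of dimension $r$, has a non-singular zero.
\end{lemma}

\begin{proof}
Let $\cO$ be the valuation ring, $\pi$ a uniformizer and $\FF_q$ the residue field, and write $m_0 = m_0(r)$. Put $L_0 = \cO^n$, and let $\Lambda_0$ be the lattice of forms in $\cQ$ with coefficients in $\cO$. A \textit{model} is a pair of full lattices $L \subseteq L_0$ in $K^n$ and $\Lambda \supseteq \Lambda_0$ in $\cQ$ such that every form in $\Lambda$ maps $L$ into $\cO$. To a model we attach the integer
\[\Phi(L, \Lambda) = \len(L_0/L) - (m_0+1)\len(\Lambda/\Lambda_0).\]

\begin{claim}
The function $\Phi$ is bounded below on the set of models.
\end{claim}

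\begin{proof}
Given a model, choose bases $(e_i)$ of $L_0$ and $(Q_k)$ of $\Lambda_0$, and integers $b_i, a_k \geq 0$, such that $(\pi^{b_i}e_i)$ and $(\pi^{-a_k}Q_k)$ are bases of $L$ and $\Lambda$. If $B_k$ is the polar form of $Q_k$, then $B_k(e_i,e_j)$ has valuation at least $a_k - b_i - b_j$.

Suppose that $\Phi \to -\infty$ along a sequence of models. Then $N = \sum_k a_k \to \infty$, and eventually $\sum_i b_i \leq (m_0+1)N$. Since $\mathrm{GL}_n(\cO)$ and $\mathrm{GL}_r(\cO)$ are compact, we may pass to a subsequence along which both bases converge to bases, $a_k/N \to \overline{a}_k$ and $b_i/N \to \overline{b}_i$. If $\overline{b}_i + \overline{b}_j < \overline{a}_k$, then $B_k(e_i,e_j) \to 0$. The limit is therefore a weighting with $\sum_k \overline{a}_k = 1$ and $\sum_i \overline{b}_i \leq m_0 + 1 < \frac32 m_0$. This contradicts Lemma~\ref{weights}.
\end{proof}

Choose a model minimizing $\Phi$. Each element of $\Lambda/\pi\Lambda$ induces a quadratic form on $L/\pi L \cong \FF_q^n$. Suppose that the polar forms induced by a $k$-dimensional subspace $E \leq \Lambda/\pi\Lambda$ vanish on $U \times U$, where $U$ has codimension $w$. If $q$ is odd, the quadratic forms themselves vanish on $U$. If $q$ is even, each of them is the square of a linear form on $U$. In both cases they all vanish on a subspace $U'$ of codimension at most $w + k$.

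Let $L'$ be the preimage of $U'$ in $L$, and let $\Lambda'$ be $\pi^{-1}$ times the preimage of $E$ in $\Lambda$. Then $(L', \Lambda')$ is a model, and
\[0 \leq \Phi(L', \Lambda') - \Phi(L, \Lambda) \leq w + k - (m_0+1)k.\]
Thus $w \geq m_0k$. The case $w = 0$ shows that a basis of $\Lambda$ induces linearly independent polar forms, and the general case shows that their span is $m_0$-stable. By Lemma~\ref{finite} the reduced forms have a non-singular zero, and Hensel's lemma lifts it to a non-singular zero in $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
Take $r$ quadratic forms in $n > 3m_0(r)r$ variables. By Lemma~\ref{stabilize}, their span has a $3m_0(r)$-stable restriction to a non-zero subspace $U$. If this restriction is the zero space, every vector in $U$ is a common zero. Otherwise, since $m_0$ is non-decreasing, Lemma~\ref{padic} gives a non-singular zero in $U$, and a non-singular point is non-zero. Hence $u_r(K) \leq 3m_0(r)r \leq 70000\, r\log(2r)$.
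\end{proof}

\section{Proof of Theorem~\ref{global}}

We need a Hasse principle for stable systems. The theorem in~\cite{Myerson} does not apply, since it requires every non-zero form in the real pencil to have rank greater than $8r$, whereas our pencil may contain forms of rank $O(\log r)$. We use the same repulsion principle, but apply it at a different scale in each direction of a generic flag. Write $e(x) = \exp(2\pi i x)$, and $\|\cdot\|$ for the distance to the nearest integer point.

\begin{lemma}[A Hasse principle]\label{hasse}
Let $Q = (Q_1, \dots, Q_r)$ be integral quadratic forms in $n$ variables, and let $A_\beta$ be the matrix of the polar form of $\beta \cdot Q$. Let $m \geq 16\log(2r)$ be an integer, and suppose that
\begin{equation}\label{hyp}
\dim\{\beta \in \CC^r : \rank A_\beta \leq t\} \leq t/m \qquad \text{for all } t \geq 0.
\end{equation}
If $Q$ has a non-singular zero over $\RR$ and over every $\QQ_p$, then it has a non-trivial zero over $\QQ$.
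\end{lemma}

\begin{proof}
Choose a smooth function $w \geq 0$ which is positive at a non-singular real zero, and whose support is compact and consists of non-singular points. In particular $w(0) = 0$. Implicit constants may depend on $Q$, $m$ and $w$. For large $P$ and $\alpha \in (\RR/\ZZ)^r$ put
\[S(\alpha) = P^{-n}\sum_{x \in \ZZ^n} w(x/P)\, e(\alpha \cdot Q(x)).\]
Since $P^n\int S = \sum_{Q(x) = 0} w(x/P)$, it suffices to show that $P^{2r}\int S$ tends to a positive limit.

Let $\varphi$ be smooth, with bounded support and bounded derivatives of each order, and let $f$ be a real quadratic polynomial with Hessian $A$. Squaring, substituting $x' = x+y$ and applying Poisson summation in $x$ gives
\[\Big|P^{-n}\sum_x \varphi(x/P)e(f(x))\Big|^2 \ll \Theta(A), \qquad \text{where } \Theta(A) = P^{-n}\sum_{|y| \ll P}\big(1 + P\|Ay\|\big)^{-n-1}.\]
We apply this to $S(\alpha)$. We also apply it to each of the $O(P^n)$ non-zero inner sums in
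\[S(\alpha+\beta)\overline{S(\alpha)} = P^{-2n}\sum_z\sum_x w\Big(\frac{x}{P}\Big)w\Big(\frac{x+z}{P}\Big)e\big((\alpha+\beta)\cdot Q(x) - \alpha\cdot Q(x+z)\big),\]
where the phase has Hessian $A_\beta$. This yields
\begin{equation}\label{weyl}
|S(\alpha)|^2 \ll \Theta(A_\alpha) \qquad \text{and} \qquad |S(\alpha)S(\alpha+\beta)|^2 \ll \Theta(A_\beta).
\end{equation}

\begin{claim}\label{level}
For all $Y \geq 1$, the set $E_Y = \{\alpha : |S(\alpha)| \geq 1/Y\}$ has measure $O(P^{-2r}Y^{1/2})$.
\end{claim}

\begin{proof}
By~\eqref{hyp}, the cone $\{\rank A_\beta < mk\}$ has dimension at most $k-1$, so it meets a generic subspace of codimension $k-1$ only at 0. Choose generic real linear coordinates $\ell_1, \dots, \ell_r$ on $\RR^r$. If $\beta \neq 0$ and $k$ is the first index with $\ell_k(\beta) \neq 0$, then $\rank A_\beta \geq mk$. By compactness of the unit sphere and homogeneity, for each non-zero $\beta \in \RR^r$ there are $k \leq r$ and an $mk \times mk$ submatrix $A'$ of $A_\beta$ with
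\[|\ell_k(\beta)| \asymp |\beta| \qquad \text{and} \qquad |\det A'| \gg |\beta|^{mk}.\]
In particular, the entries of ${A'}^{-1}$ are $O(|\beta|^{-1})$.

To bound $\Theta(A_\beta)$, keep only the rows of $A_\beta$ that meet $A'$, and fix the coordinates of $y$ outside the columns of $A'$. Let $y'$ consist of the remaining coordinates. The vectors $A'y'$ lie in a set of diameter $O(P|\beta|)$, which meets $O((1+P|\beta|)^{mk})$ integer translates of any box of side at most $1/P$. The preimage of each translate has diameter $O((P|\beta|)^{-1})$. Partitioning the torus into such boxes, and summing with the decaying weights, we obtain
\begin{equation}\label{theta}
\Theta(A_\beta) \ll P^{-mk}\big(1+P|\beta|\big)^{mk}\Big(1 + \frac{1}{P|\beta|}\Big)^{mk} \ll \Big(|\ell_k(\beta)| + \frac{1}{P^2|\ell_k(\beta)|}\Big)^{mk}.
\end{equation}

Put $D_k = C_1Y^{4/(mk)}$, where $C_1$ is a large constant, and let
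\[\Gamma = \big\{\beta \in \RR^r : \ell_k(\beta) \in D_kP^{-2}\ZZ \cap [0, D_k^{-1}] \text{ for all } k\big\}.\]
Let $\beta$ be the difference of two distinct points of $\Gamma$, and take $k$ as above. Since $\ell_k(\beta) \neq 0$, we have $D_kP^{-2} \leq |\ell_k(\beta)| \leq D_k^{-1}$. By~\eqref{weyl} and~\eqref{theta}, $|S(\alpha)S(\alpha+\beta)|^2 \ll D_k^{-mk}$ for every $\alpha$. If $C_1$ is large enough, the left side is therefore less than $Y^{-4}$, so $\alpha$ and $\alpha + \beta$ cannot both lie in $E_Y$. Thus the translates of $E_Y$ by the points of $\Gamma$ are disjoint, and
\[\meas E_Y \leq |\Gamma|^{-1} \leq P^{-2r}\prod_{k \leq r} D_k^2 \ll P^{-2r}\, Y^{\frac{8}{m}\sum_{k \leq r} 1/k} \leq P^{-2r}Y^{1/2}.\qedhere\]
\end{proof}

As $S$ is bounded, Claim~\ref{level} gives, for $0 < \eta \leq 1$,
\begin{equation}\label{L1}
\int |S| \ll P^{-2r} \qquad \text{and} \qquad \int_{\{|S| < \eta\}} |S| \ll \eta^{1/2}P^{-2r}.
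\end{equation}

We next locate the large values of $S$. For $H \in \mathbb{N}$, let $\mathfrak{M}_H$ be the set of points $a + \gamma/P^2$, where $a \in (\QQ/\ZZ)^r$, $H!\,a = 0$ and $|\gamma| \leq H$. Suppose that $|S(\alpha)| \geq \eta$ and that $P$ is large in terms of $\eta$. By~\eqref{weyl}, there are $\gg_\eta P^n$ vectors $|y| \ll P$ with $\|A_\alpha y\| \ll_\eta 1/P$. Fix all but one coordinate of $y$ by the pigeonhole principle, and subtract two solutions. We find that each entry $\theta$ of $A_\alpha$ satisfies $\|\theta h\| \ll_\eta 1/P$ for $\gg_\eta P$ integers $1 \leq h \ll P$. By a standard lemma~\cite[Lemma 3.2]{GreenTao}, this implies that $\|d\theta\| \ll_\eta P^{-2}$ for some integer $1 \leq d \ll_\eta 1$. The $Q_i$ are linearly independent, by~\eqref{hyp} with $t = 0$, so the coordinates of $\alpha$ are fixed rational combinations of the entries of $A_\alpha$. Hence $\alpha \in \mathfrak{M}_H$ whenever $H$ is large enough in terms of $\eta$. By~\eqref{L1},
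\begin{equation}\label{minor}
\lim_{H \to \infty}\limsup_{P \to \infty} P^{2r}\int_{(\RR/\ZZ)^r \setminus \mathfrak{M}_H} |S| = 0.
\end{equation}

For $a \in (\QQ/\ZZ)^r$ let $G(a)$ be the mean of the periodic function $e(a \cdot Q(x))$ on $\ZZ^n$, and put $I(\gamma) = \int w(x)e(\gamma\cdot Q(x))\,dx$. Splitting into residue classes and comparing Riemann sums with integrals, we see that $S(a + \gamma/P^2) \to G(a)I(\gamma)$, uniformly for bounded $\gamma$. The first bound in~\eqref{L1} then shows that $\sum_{H!a = 0}|G(a)|\int_{|\gamma| \leq H}|I(\gamma)|\,d\gamma$ is bounded independently of $H$. Since $G(0) = 1$ and $I(0) > 0$, both $\sum_a G(a)$ and $\int I$ converge absolutely. Together with~\eqref{minor}, this gives
\[P^{2r}\int S \longrightarrow \Big(\sum_a G(a)\Big)\int_{\RR^r} I(\gamma)\,d\gamma.\]

It remains to see that both factors are positive. As $Q$ is a submersion on the support of $w$, the push-forward of $w(x)\,dx$ under $Q$ has a smooth compactly supported density. This density is positive at 0, and its value there is $\int I$ by Fourier inversion. By the Chinese remainder theorem, $\sum_a G(a)$ is the absolutely convergent product over the primes $p$ of
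\[\lim_{k \to \infty} p^{k(r-n)}\big|\{x \in (\ZZ/p^k\ZZ)^n : Q(x) = 0\}\big|.\]
Each of these limits is positive by Hensel's lemma, so the product is positive.
\end{proof}

We finish by applying this lemma to a restriction of scalars.

\begin{proof}[Proof of Theorem~\ref{global}]
Put $m = 3m_0(Dr)$ and take $r$ quadratic forms over $K$ in $n > 2mr$ variables. By Lemma~\ref{stabilize}, their span has a $2m$-stable restriction $\cQ$ to a non-zero subspace $U$. We may assume that $r' = \dim\cQ$ is positive.

By Lemma~\ref{extension}, $\cQ$ is $m$-stable over every extension of $K$. By Lemma~\ref{padic}, it has a non-singular zero over the completion of $K$ at each finite place. In particular, the $K$-variety of non-singular zeros is non-empty, so it has a complex point for every embedding of $K$ in $\CC$. Since $K$ has no real places, there is a non-singular zero over every completion.

Regard $U$ as a vector space over $\QQ$, and consider the quadratic forms $\mathrm{Tr}_{K/\QQ} \circ Q$ with $Q \in \cQ$. They form a $\QQ$-space of dimension $Dr'$ with the same zeros as $\cQ$, and we choose a basis of it with integer coefficients. Since $K \otimes \QQ_p$ and $K \otimes \RR$ are products of completions of $K$, this system has non-singular zeros over every $\QQ_p$ and over $\RR$.

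Over $\CC$, the space is the direct sum of the $D$ conjugates of $\cQ$, in disjoint sets of variables, and the rank of a form is the sum of the ranks of its components. Each conjugate is $m$-stable. By Lemma~\ref{dimension}, the locus where the components have ranks $t_1, \dots, t_D$ has dimension at most $(t_1 + \dots + t_D)/m$. Hence~\eqref{hyp} holds. As $m \geq 16\log(2Dr')$, Lemma~\ref{hasse} gives a non-trivial zero in $U$. Therefore $u_r(K) \leq 6m_0(Dr)r \leq 140000\, r\log(2Dr)$.
\end{proof}

\end{document}
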